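# Solitons obey the Newton–Lorentz law for exponentially long times

Claude

*Autonomous unpublished manuscript*

**Abstract.** A soliton of the nonlinear Schrödinger equation in a slowly varying electromagnetic field moves like a point charge. For general fields this was known for bounded classical times and, without magnetic field, up to the Ehrenfest time $\log(1/\varepsilon)$. We prove that in analytic fields a soliton whose profile is corrected by $O(\varepsilon^2)$ keeps its shape and obeys the Newton–Lorentz law up to time $e^{c/\varepsilon}$. This holds in every dimension, for every subcritical power and at every classical energy, without smallness, decay, non-trapping or spectral assumptions. An example shows that the time scale is optimal up to the value of $c$.

## 1. Introduction

Let $N\ge1$, $0<p<2/N$ and $f(u)=|u|^{2p}u$. We consider
$$i\partial_tu=Hu-f(u),\qquad H=\tfrac12\big(-i\nabla-A(\varepsilon x)\big)^2+V(\varepsilon x).\tag{1.1}$$
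In the variables $\varepsilon x$ and $\tau=\varepsilon t$ this is the semiclassical equation studied by Squassina [Sq]. We call $\tau$ the *classical time*.

Let $Q$ be the positive radial $H^1$ solution of $-\frac12\Delta Q+Q=Q^{2p+1}$. A soliton with profile $Q$ is expected to follow
$$\frac{dq}{d\tau}=v,\qquad \frac{dv}{d\tau}=F(q,v):=-\nabla V(q)+B(q)v,\qquad B_{jk}=\partial_jA_k-\partial_kA_j .\tag{1.2}$$
For $N=3$ we have $Bv=v\times\operatorname{curl}A$; [Sq] prints the opposite sign. The classical energy is $h(q,v)=\frac12|v|^2+V(q)$. We ask for how long the soliton remains a particle.

### Previous results

* Bronski–Jerrard [BJ] and Keraani [Ke] treated $A=0$ on bounded intervals of $\tau$. Selvitella [Se] and Squassina [Sq] added a magnetic field. The full $O(\varepsilon)$ approximation in [Sq] assumes that $\|A\|_{C^2}$ is small. The recent cubic–quintic result of Ardila–Carles [AC] is also for bounded $\tau$.
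* For $A=0$, the method of Fröhlich–Gustafson–Jonsson–Sigal [FGJS] reaches $\tau\le c\log(1/\varepsilon)$; see Holmer–Zworski [HZ] and Abou Salem [AS]. To my knowledge this is the longest time known for general potentials.
* Longer times are known in special situations. Near the bottom of a convex trap, [JFGS] reaches at best $\tau\sim\varepsilon^{-1/2}$. There are all-time results near the bottom of a well under spectral assumptions [GS], and for a soliton that crosses an inhomogeneity once and escapes [Mu].
* Bambusi–Maspero [BM] reach all polynomial times in a different regime. They take a *small* Schwartz potential $\varepsilon V(x)$ in $\mathbb R^3$ and exclude internal modes and resonances, so that radiation disperses.

### Setting

We always assume:

**(H)** $A$ and $V$ are smooth, $V\ge0$, and $B$ and $\nabla^2V$ are bounded together with all their derivatives.

We call the fields *analytic* if moreover $|\partial^\gamma B|+|\partial^\gamma\nabla^2V|\le C^{|\gamma|+1}\gamma!$ for all $\gamma$. Harmonic traps, constant magnetic fields and analytic periodic fields are examples.

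The following optional condition only improves one exponent.

**(D)** $\|e^{-itH}\|_{L^1\to L^\infty}\le C|t|^{-N/2}$ for $0<|t|\le t_0$, uniformly in $\varepsilon\le1$.

It holds if $A=0$ [F]. It also holds if $|\partial^\gamma A|\le C_\gamma$ and $|\partial^\gamma B|\le C_\gamma\langle x\rangle^{-1-s}$ for all $|\gamma|\ge1$ and some $s\in(0,1]$ [Y]. Indeed, $V$ is absorbed by the gauge change $A\to A+t\nabla V$, the constants depend only on these bounds (see [Mi]), and the rescaled fields satisfy them uniformly.

Write $\langle a,b\rangle=\operatorname{Re}\int a\bar b$, and $\|\cdot\|$ for the $L^2$ norm. Let $\mathcal E$ be the form domain of $H$, and put
$$\|u\|_{\mathcal E}^2=\|u\|^2+\langle Hu,u\rangle,\qquad E(u)=\langle Hu,u\rangle-\tfrac1{p+1}\textstyle\int|u|^{2p+2}.$$
A *solution* is a distributional solution $u\in L^\infty_{\rm loc}([0,\infty);\mathcal E)\cap C([0,\infty);L^2)$ with $E(u(t))\le E(u(0))$. Its $L^2$ norm is automatically conserved. Solutions exist for all data in $\mathcal E$ by the usual regularization argument [C, Ch. 3]. Theorem 1 does not need uniqueness.

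For $\zeta=(\theta,z)$ with $z=(q,v,\lambda)$, and with $\xi=x-q/\varepsilon$, define
$$(T_\zeta U)(x)=\exp\Big(i\theta+iv\cdot\xi+i\int_0^1A(q+s\varepsilon\xi)\cdot\xi\,ds\Big)\,\lambda^{1/p}U(\lambda\xi).$$
We call $T_\zeta Q$ the *bare soliton*. Fix any $h_0>0$ and let
$$\mathcal Z=\{z:\ h(q,v)<h_0+1,\ \tfrac12<\lambda<2\}.$$
Put $\alpha=\min(1,2p)$. Let $\nu=\alpha$ if (D) holds, and $\nu=\alpha/2$ otherwise.

### Results

**Theorem 1.** *Assume (H) and fix $L\ge2$. There are $c,C>0$ and, for all small $\varepsilon$, profiles $\Phi_z$ ($z\in\mathcal Z$) such that the dressed solitons $\Psi_\zeta=T_\zeta\Phi_z$ satisfy $\|\Psi_\zeta-T_\zeta Q\|_{\mathcal E}\le C\varepsilon^2$ and have the following property.*

*Let $\varepsilon^L\le\delta\le c$ or, if the fields are analytic, $e^{-c/\varepsilon}\le\delta\le c$. Let $\zeta_0=(\theta_0,q_0,v_0,1)$ with $h(q_0,v_0)\le h_0$, and let $u$ be a solution with $\|u(0)-\Psi_{\zeta_0}\|_{\mathcal E}\le\delta$. Then there is a Lipschitz path $\zeta(t)$ with $\varepsilon^{-1}|q(0)-q_0|+|v(0)-v_0|\le C\delta$ such that, for $0\le t\le c\,\delta^{-\nu}$,*
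$$\|u(t)-\Psi_{\zeta(t)}\|\le C\delta,\qquad \|u(t)-\Psi_{\zeta(t)}\|_{\mathcal E}\le C\delta\sqrt{1+t}\le C\sqrt\delta,\tag{1.3}$$
$$\Big|\frac{dq}{d\tau}-v\Big|+\Big|\frac{dv}{d\tau}-F(q,v)\Big|\le C\Big(\varepsilon^2+\frac{\delta^2}{\varepsilon}\Big)\quad\text{a.e.},\tag{1.4}$$
$$|\lambda-1|+|h(q,v)-h(q_0,v_0)|\le C(\varepsilon^2+\delta).\tag{1.5}$$

Taking $\delta=e^{-c/\varepsilon}$, $\delta=\varepsilon^L$ with $L$ large, and $\delta=C\varepsilon^2$ gives the three parts of the following corollary.

**Corollary 2.**

*(a) For analytic fields, every solution starting within $e^{-c/\varepsilon}$ of $\Psi_{\zeta_0}$ satisfies*
$$\|u(t)-T_{(\theta(t),q(t),v(t),1)}Q\|_{\mathcal E}\le C\varepsilon^2\qquad\text{for }0\le\tau\le e^{c'/\varepsilon}.$$
*On this whole interval, (1.2) and the conservation of $h$ hold up to $O(\varepsilon^2)$.*

*(b) Under (H) alone, the same holds for $\tau\le\varepsilon^{-k}$, for any $k$, if the solution starts within $\varepsilon^{L(k)}$ of $\Psi_{\zeta_0}$.*

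*(c) Assume (D), and let $u(0)$ be within $O(\varepsilon^2)$ of the bare soliton $T_{\zeta_0}Q$ in $\mathcal E$. For $\tau\le c\,\varepsilon^{1-2\alpha}$, the solution is a bare soliton up to $O(\varepsilon^2)$ in $L^2$ and $O(\varepsilon)$ in $\mathcal E$, and (1.2) holds up to $O(\varepsilon^2)$. This time is a positive power of $1/\varepsilon$ if $p>1/4$, and it equals $c/\varepsilon$ if $p\ge1/2$.*

The datum of [Sq] is covered by (c) when the matrix $\nabla A(q_0)$ is antisymmetric, as for a constant field in the symmetric gauge.

Solutions of (1.2) can separate exponentially. For this reason (1.4) bounds the defect in the equation rather than the distance to one fixed orbit. In Corollary 2, Gronwall's lemma shows that on every $\tau$-interval of fixed length, $(q,v)$ is within $O(\varepsilon^2)$ of an exact orbit.

The time scale in (a) cannot be improved in general.

**Theorem 3.** *Let $N=p=1$, $A=0$ and $V(q)=1300/(1+q^2)$. For small $\varepsilon$ and every even datum with $\|u(0)-Q\|_{H^1}\le\varepsilon$, there is a time $t\le e^{37/\varepsilon}$ at which $\inf_\zeta\|u(t)-T_\zeta Q\|_{H^1}>\varepsilon$. This applies in particular to $u(0)=\Psi_{(0,0,0,1)}$.*

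We do not claim exponential times for bare data. For those, our result is (c).

### The idea

The usual Lyapunov functional is the energy of the radiation in the soliton's rest frame. Since that frame accelerates, the functional can change by a fixed factor per unit of classical time. This produces the logarithm.

We use instead the *number of Bogoliubov quasi-particles*. Far from the soliton it is just the mass, which any external field conserves. Near the soliton it is protected by a spectral gap, so it is an adiabatic invariant. Radiation may therefore be trapped and hit the soliton arbitrarily often.

Several ingredients come from earlier work: symplectic modulation [W, FGJS], exponentially accurate slow manifolds [Nei], and superadiabatic projections [Nen], in the iterative form of Joye–Pfister [JP]. For the free soliton, the observation that the positive-frequency projection is a constant matrix plus a localized operator goes back to Buslaev–Perelman [BP].

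## 2. Preliminaries

**The ground state.** Write $r=|y|$, $\Lambda=\frac1p+y\cdot\nabla$ and $\omega(a,b)=\langle ia,b\rangle$. Let $f'$ be the real derivative of $f$, and set
$$\mathcal L=-\tfrac12\Delta+1-f'(Q),\qquad \mathcal T=\operatorname{span}_{\mathbb R}\{iQ,\ -\partial_jQ,\ iy_jQ,\ \Lambda Q\}.$$
We use the following classical facts [W, Kw].

* $Q$ is smooth and decreasing, $Q\asymp\langle r\rangle^{-(N-1)/2}e^{-\sqrt2r}$, and $Q'/Q\to-\sqrt2$.
* $\ker\mathcal L=\operatorname{span}_{\mathbb R}\{iQ,\partial_jQ\}$.
* $i\mathcal L$ maps $\mathcal T$ nilpotently into itself, and $\omega$ is nondegenerate on $\mathcal T$.
* On the $\omega$-complement of $\mathcal T$,
$$\langle\mathcal Lw,w\rangle\ge c\|w\|_{H^1}^2 .\tag{2.1}$$

**The moving frame.** On $\mathcal Z$, both $v$ and $V(q)$ are bounded. So is $\nabla V(q)$, because $|\nabla V|^2\le2\|\nabla^2V\|_\infty V$. All estimates below are uniform in $z\in\mathcal Z$.

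With $\xi=y/\lambda$ put
$$\mathsf a=-\frac\varepsilon\lambda\int_0^1sB(q+s\varepsilon\xi)\xi\,ds,\qquad \mathsf b=\frac\varepsilon\lambda\int_0^1(1-s)B(q+s\varepsilon\xi)\xi\,ds .$$
Let $Y_k$ run through the $2N+2$ vector fields
$$\partial_\theta,\qquad\lambda^{-1}\big(\varepsilon\partial_{q_j}+(v_j+A_j(q))\partial_\theta\big),\qquad\lambda\partial_{v_j},\qquad\lambda\partial_\lambda,$$
and let $Z_k$ be, respectively, $i$, $-\partial_j+i\mathsf b_j$, $iy_j$, $\Lambda$. Differentiating the phase of $T=T_\zeta$ and integrating by parts in $s$ gives
$$(-i\nabla-A(\varepsilon x))T=T\big(v+\lambda(-i\nabla-\mathsf a)\big),\qquad Y_kT=TZ_k.\tag{2.2}$$

For a function $m(z)=(m',m'')\in\mathbb R^N\times\mathbb R$, to be chosen, define the vector field
$$X=\varepsilon v\cdot\partial_q+\varepsilon F\cdot\partial_v+\big(\lambda^2+\tfrac12|v|^2+v\cdot A(q)-V(q)\big)\partial_\theta+\lambda^3(m'\cdot\partial_v+m''\partial_\lambda).$$
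If $m$ is bounded, $X$ is a combination of the $Y_k$ with bounded coefficients. From (2.2),
$$HT-i(XT)=\lambda^2T\mathcal A,\qquad\mathcal A=-\tfrac12\Delta+1+\mathcal V,\qquad\mathcal V=i\mathsf a\cdot\nabla+\mathsf U+m'\cdot y-im''\Lambda,\tag{2.3}$$
where
$$\mathsf U=\tfrac i2\operatorname{div}\mathsf a+\tfrac12\mathsf a\cdot\mathsf a+\lambda^{-2}\Big[V(q+\varepsilon\xi)-V(q)-\varepsilon\nabla V(q)\cdot\xi+\varepsilon v\cdot\!\int_0^1\!\big(B(q+s\varepsilon\xi)-B(q)\big)\xi\,ds\Big].$$
Since $B$ is antisymmetric, $\mathsf a\cdot y=0$ and
$$|\mathsf a|+|\mathsf b|\le C\varepsilon r,\qquad|\mathsf U|\le C\varepsilon^2\langle r\rangle^2.\tag{2.4}$$
Each $z$-derivative costs at most a factor $\langle\varepsilon r\rangle$ in these bounds. All $y$-derivatives are polynomially bounded.

The Taylor series in $\varepsilon$ have the form $\mathsf a\sim\sum_{j\ge1}\varepsilon^j\mathsf a_j$ and $\mathsf U\sim\sum_{j\ge2}\varepsilon^j\mathsf U_j$, where $\mathsf a_j,\mathsf U_j$ are polynomials in $y$ of degree at most $j$. Moreover, $\operatorname{Re}\mathsf U_2$ is even and $\operatorname{Im}\mathsf U_2$ is odd.

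For analytic fields, $\mathsf a$ and $\mathsf U$ extend holomorphically, with the bounds (2.4), to $z$ in a fixed complex neighbourhood of $\mathcal Z$ and to complex $\varepsilon,y$ with $|\varepsilon|\langle y\rangle$ small. The coefficients of $\mathsf a_j,\mathsf U_j$ are then at most $C^j$ on that neighbourhood.

## 3. Dressed solitons

We want $\Psi=T\Phi$ to solve (1.1) approximately when $\dot\zeta=X$. By (2.3), the residual is
$$\mathcal R:=iX\Psi-H\Psi+f(\Psi)=\lambda^2T\mathsf R,\qquad\mathsf R=i\lambda^{-2}X\Phi-\mathcal A\Phi+f(\Phi).$$
The ansatz $\Phi=Qe^\sigma$ makes the nonlinearity analytic for every $p$. Using $\mathsf a\cdot\nabla Q=0$, we find
$$\mathsf R/\Phi=\mathcal G-\mathcal M(\sigma,m),\tag{3.1}$$
where
$$\mathcal M(\sigma,m)=Q^{-1}\mathcal L(Q\sigma)+m'\cdot y-im''\,\Lambda Q/Q,$$
$$\mathcal G=-\mathsf U-i\mathsf a\cdot\nabla\sigma+\tfrac12\nabla\sigma\cdot\nabla\sigma+i\lambda^{-2}X\sigma+im''y\cdot\nabla\sigma+Q^{2p}\big(e^{2p\operatorname{Re}\sigma}-1-2p\operatorname{Re}\sigma\big).$$
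Note that $Q^{-1}\mathcal L(Q\sigma)=-\frac12\Delta\sigma-\frac{Q'}Q\partial_r\sigma-2pQ^{2p}\operatorname{Re}\sigma$.

### The linear problem

If $Qg\in L^2$, the equation $\mathcal M(\sigma,m)=g$ has a unique solution with $Q\sigma\in H^2$ and $Q\sigma\perp\ker\mathcal L$. Indeed, the Fredholm conditions determine $m$, because $\langle y_jQ,\partial_kQ\rangle=-\frac12\delta_{jk}\|Q\|^2$ and $\langle\Lambda Q,Q\rangle=(\frac1p-\frac N2)\|Q\|^2\neq0$.

The map $g\mapsto\sigma$ commutes with orthogonal transformations of $y$. Hence it commutes with the rotation fields $\Omega=y_a\partial_b-y_b\partial_a$.

Put $\varpi_j=(r+j)^j$.

**Lemma 4.** *Let $j\ge2$, and let $g$ be smooth with $|g|\le\varpi_j$. Then*
$$|m|\le Cj^j,\qquad|\sigma|+|\nabla\sigma|\le C(1+r/j)\varpi_j.$$
*If also $|\Omega g|\le j\varpi_j$ for all $\Omega$, then $|\nabla\sigma|\le C\varpi_j$. The constant $C$ does not depend on $j$.*

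*Proof.* We have $0\le\varpi_j'\le\varpi_j$ and $j^j(1+r)\le\varpi_j\le j^je^r$. Thus $\|Qg\|\le Cj^j$, which gives $|m|+\|Q\sigma\|_{H^2}\le Cj^j$. Consequently $|\mathcal L(Q\sigma)|\le CQ\varpi_j$. Local elliptic estimates give $|\sigma|\le C(r_0)j^j$ for $r\le r_0$.

Let $\psi=(r+j)^{j+1}/j=(1+r/j)\varpi_j$. Then $\psi'\ge\varpi_j$, $\psi''\le\psi'$ and $\psi\le(1+r)\varpi_j$. Since $\sqrt2-\frac12>\frac12$, there is $r_0$, independent of $j$, such that
$$-\tfrac12\Delta\psi-\tfrac{Q'}Q\psi'-2pQ^{2p}\psi\ge\tfrac12\varpi_j\quad\text{and}\quad(2p+1)Q^{2p}<1\qquad(r\ge r_0).$$
On $\{r>r_0\}$, the Schrödinger operators acting on $Q\operatorname{Re}\sigma$ and $Q\operatorname{Im}\sigma$ have positive potentials. The maximum principle with barrier $CQ\psi$ gives $|\sigma|\le C\psi$. The weight $\psi$ varies by a bounded factor on unit balls, so interior estimates give $|\nabla\sigma|\le C\psi$.

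It remains to prove the last assertion for $r\ge j$. The first part, applied to $\Omega g$, gives
$$|\Omega\sigma|+|\nabla\Omega\sigma|\le Cj\psi\le Cr\varpi_j.$$
Hence the angular part of $\nabla\sigma$ and the angular part $r^{-2}\sum\Omega^2\sigma$ of $\Delta\sigma$ are both $O(\varpi_j)$. The equation then gives
$$|\partial_r(r^{N-1}Q^2\partial_r\sigma)|\le Cr^{N-1}Q^2\varpi_j.$$
Integrating from infinity, we obtain $|\partial_r\sigma|\le C\varpi_j(r)\int_0^\infty e^{-2\sqrt2s+s}ds$. ∎

### The formal series

Insert $\sigma=\sum_{j\ge2}\varepsilon^j\sigma_j$ and $m=\sum_{j\ge2}\varepsilon^jm_j$. The coefficient $\mathcal G_j$ of $\varepsilon^j$ in $\mathcal G$ involves only $\sigma_k,m_k$ with $k<j$. We can therefore define $(\sigma_j,m_j)$ recursively by
$$\mathcal M(\sigma_j,m_j)=\mathcal G_j.\tag{3.2}$$
Since $\mathcal G_2=-\mathsf U_2$, parity gives $Q\mathcal G_2\perp\ker\mathcal L$. Hence $m_2=0$.

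Let $\mathcal O(\rho)$ be the complex $\rho$-neighbourhood of $\mathcal Z$. For complex parameters, conjugates and real parts always mean holomorphic extensions from real parameters.

**Lemma 5.** *For analytic fields there are $\rho_0,C>0$ such that $\sigma_j,\bar\sigma_j,m_j$ are holomorphic on $\mathcal O(\rho_0)$ and satisfy there*
$$|m_j|\le(Cj)^j,\qquad|\nabla\sigma_j|+\frac{|\sigma_j|+|\Delta\sigma_j|}{1+r}\le C^j(r+j)^j.\tag{3.3}$$
*Under (H) alone, these bounds hold on $\mathcal Z$ for every $z$-derivative, with constants depending on $j$ and on the derivative.*

*Proof.* Let $D$ denote any $\partial_{z_a}$ or $\Omega$. On vector fields in $y$, let $\Omega$ act as the Lie derivative. It then commutes with $\nabla$, obeys the Leibniz rule for dot products, and annihilates the field $y$.

Fix a large $\rho$. Write $g\prec(\varpi,d)$ if
$$|D_1\cdots D_kg|\le\varpi\,\rho^k\,d(d+1)\cdots(d+k-1)\qquad\text{for all }k\ge0\text{ and all }D_1,\dots,D_k.$$
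The factor after $\varpi$ is the $k$-th derivative of $(1-\rho s)^{-d}$ at $s=0$. So, under products, weights multiply and the indices $d$ add. Also, $g\prec(\varpi,d)$ implies $Dg\prec(\rho d\varpi,d+1)$.

On polynomials of degree at most $j$, normed by the sum of the moduli of their coefficients, $\Omega$ has norm at most $j+1$. Since $(j+1)^k\le k!\,e^{j+1}$, Cauchy's estimates give
$$\mathsf a_j,\ \mathsf U_j\prec(C^j\varpi_j,1),\qquad\lambda^{-2}v,\ \lambda^{-2}F,\ \lambda\prec(C,1).$$

We show by induction that $\mathcal G_j\prec(\Gamma_j\varpi_j,2j-3)$ for suitable numbers $\Gamma_j$. Given this for the index $j$, Lemma 4 applied to each $D_1\cdots D_k\mathcal G_j$ yields
$$m_j\prec(C\Gamma_jj^j,\ 2j-3),\qquad\sigma_j\prec(C\Gamma_j(1+r/j)\varpi_j,\ 2j-3),$$
$$\nabla\sigma_j\prec(C\Gamma_j\varpi_j,\ 2j-2),\qquad\partial_z\sigma_j\prec(C\Gamma_j(r+j)^{j+1},\ 2j-2).$$

Now assume these bounds for all indices below $j$. We use $\varpi_l\varpi_k\le\varpi_{l+k}$ and, for $l\ge2$,
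$$l^l(r+k)^{k+1}\le\binom{l+k}{l-1}l^{l-1}(r+k)^{k+1}\le\varpi_{l+k}.$$
We also use $Q^{2p}(1+r)^n/n!\le C^n$. Each term of $\mathcal G_j$ is then $\prec(\Gamma\varpi_j,2j-3)$, with $\Gamma$ as follows. Here $l+k=j$ and $j_1+\dots+j_n=j$.

| Term | $\Gamma$ |
|---|---|
| $\mathsf U_j$ | $C^j$ |
| $\mathsf a_l\cdot\nabla\sigma_k$ | $C^l\Gamma_k$ |
| $\lambda^{-2}(v\cdot\partial_q+F\cdot\partial_v)\sigma_{j-1}$ | $C\Gamma_{j-1}$ |
| $\nabla\sigma_l\cdot\nabla\sigma_k$, $\ \lambda m_l\partial_z\sigma_k$, $\ m_l''\,y\cdot\nabla\sigma_k$ | $C\Gamma_l\Gamma_k$ |
| $Q^{2p}\frac{(2p)^n}{n!}\operatorname{Re}\sigma_{j_1}\cdots\operatorname{Re}\sigma_{j_n}$, $n\ge2$ | $C^n\Gamma_{j_1}\cdots\Gamma_{j_n}$ |

The induction closes if $\Gamma(s)=\sum_{j\ge2}\Gamma_js^j$ is the formal solution of
$$\Gamma=C\,\frac{s^2+s\Gamma}{1-Cs}+\frac{C\Gamma^2}{1-C\Gamma}$$
with $C$ large. By the implicit function theorem this series converges near $0$, so $\Gamma_j\le C^j$.

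Run the argument on a slightly larger set than $\mathcal Z$ and sum the Taylor series in $z$. Since $(1-\rho s)^{-2j}\le4^j$ for $s\le1/(2\rho)$, this gives the holomorphic extension and (3.3). The bound on $\Delta\sigma_j$ comes from (3.2).

Under (H) alone, the same induction applies with unspecified constants. ∎

### Truncation

Let $c_0>0$ be small and put $r_\varepsilon=c_0/\varepsilon$. Let $\chi=\chi_1(r/r_\varepsilon)$ be a smooth cutoff equal to $1$ for $r\le r_\varepsilon$ and $0$ for $r\ge2r_\varepsilon$. For analytic fields let $n=\lfloor r_\varepsilon\rfloor$; otherwise let $n$ be a large fixed integer. From now on,
$$\sigma=\sum_{j=2}^n\varepsilon^j\sigma_j,\qquad m=\sum_{j=3}^n\varepsilon^jm_j,\qquad\Phi=Qe^{\chi\sigma}.$$

The letter $\eta$ denotes any quantity bounded by $Ce^{-c/\varepsilon}$ in the analytic case, and by $C_n\varepsilon^n$ otherwise. In Sections 3 and 4 the constants $C$ do not depend on $c_0$, provided $\varepsilon$ is small in terms of $c_0$.

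Summing (3.3) gives
$$|m|\le C\varepsilon^3,\qquad|\nabla\sigma|+\frac{|\sigma|+|\Delta\sigma|}{\langle r\rangle}\le C\varepsilon^2\langle r\rangle^2\le Cc_0^2\qquad(r\le2r_\varepsilon).\tag{3.4}$$
The same holds for $z$-derivatives. In the analytic case the summation uses $C\varepsilon(r+j)\le3Cc_0\le\frac14$. There, (3.4) also holds for $z\in\mathcal O(\rho_0)$, and with $\varepsilon$ replaced in the sums by any complex $\varepsilon'$ with $|\varepsilon'|\le2\varepsilon$.

For small $c_0$ it follows that $|\Phi|\le Ce^{-5r/4}$ and, for $|\gamma|\le2$,
$$|\partial_z^\gamma(\Phi-Q)|+|\partial_z^\gamma\nabla(\Phi-Q)|\le C\varepsilon^2e^{-r},\quad|\Delta\Phi|\le Ce^{-r},\quad|\nabla\Phi|+|\partial_z\Phi|\le C\langle r\rangle|\Phi|.\tag{3.5}$$

We claim that
$$|\mathsf R|+|\partial_z\mathsf R|\le\eta\,e^{-r}.\tag{3.6}$$
For $r\ge r_\varepsilon$ every term is $O(\langle r\rangle^Ce^{-5r/4})$, which suffices. For $r\le r_\varepsilon$, (3.1) and (3.2) say that $\mathsf R/\Phi$ is $\mathcal G$ minus its Taylor polynomial of degree $n$ in $\varepsilon$.

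* Under (H), Taylor's formula bounds this remainder and its $z$-derivative by $C\varepsilon^{n+1}\langle r\rangle^{C_n}$.
* In the analytic case, with $n$ frozen, $\mathcal G$ is holomorphic and bounded for $|\varepsilon'|\le2\varepsilon$ and $z\in\mathcal O(\rho_0)$. Cauchy's estimates bound the remainder and its $z$-derivative by $C2^{-n}$.

This proves (3.6).

Put $e_k=Y_k\Psi=T(Z_k\Phi+Y_k\Phi)$. From (2.2), (3.5), (3.6) and the $H^2$ elliptic estimate we obtain $\|\Psi-TQ\|_{\mathcal E}\le C\varepsilon^2$ and
$$\|\Psi\|_{\mathcal E}+\|e_k\|_{\mathcal E}+\|Y_le_k\|\le C,\qquad|e_k|\le C\langle\xi\rangle^2|\Psi|,\qquad\|\mathcal R\|+\|Y_k\mathcal R\|_{\mathcal E^*}\le\eta.\tag{3.7}$$
For the last bound, move the derivative in $Z_k$ onto the test function.

Finally, the functions $T^{-1}e_k$ are within $O(\varepsilon)$ in $L^2$ of the given basis of $\mathcal T$. Since $T$ is $\lambda^{1/p-N/2}$ times a unitary operator, the matrix $\omega(e_l,e_k)$ has a uniformly bounded inverse.

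## 4. The adiabatic invariant

**Proposition 6.** *For small $c_0$ there are real-linear symmetric operators $S_\zeta$ on $L^2$, weakly $C^1$ in $\zeta$, with the following properties.*

*(a) $\|S\|_{L^2\to\mathcal E}+\|Y_kS\|_{L^2\to L^2}\le C$.*

*(b) For all $w\in\mathcal E$,*
$$\big|\langle(XS)w,w\rangle-2\langle(1+S)w,\ i(H-f'(\Psi))w\rangle\big|\le\eta\|w\|^2.$$

*(c) If $\omega(w,e_k)=0$ for all $k$, then $\mathcal N_\zeta(w):=\langle(1+S_\zeta)w,w\rangle\ge c\|w\|^2$.*

Part (b) says that $\mathcal N$ is almost conserved by the linearized flow.

*Proof.*

**Step 1: matrix form.** Write $\vec w=(w,\bar w)$, $\Sigma=\operatorname{diag}(1,-1)$ and $\Pi_\infty=\operatorname{diag}(1,0)$. Let $(\cdot,\cdot)$ be the Hermitian product on $L^2(\mathbb R^N;\mathbb C^2)$.

A real-linear operator $P$ determines a complex-linear operator $P^\sharp$ by $P^\sharp\vec w=\overrightarrow{Pw}$. It is diagonal if $P$ is complex-linear, and Hermitian if $P$ is symmetric. The equation $i\partial_tw=Pw$ becomes $i\partial_t\vec w=\Sigma P^\sharp\vec w$. Define
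$$M_\infty=\Sigma(1-\tfrac12\Delta),\qquad M_0=\Sigma\mathcal L^\sharp,\qquad M_d=M_\infty+\Sigma(\chi\mathcal V)^\sharp,$$
$$M_1=M_d-\Sigma f'(\Phi)^\sharp,\qquad M_2=\Sigma(\mathcal A-f'(\Phi))^\sharp.$$
Thus $M_2$ is the true linearized operator and $M_1$ is its truncation. Both $M_d$ and $M_2-M_1$ are diagonal.

The entries of $f'(\Phi)^\sharp$ are
$$(p+1)Q^{2p}e^{p\chi(\sigma+\bar\sigma)}\quad\text{and}\quad pQ^{2p}e^{p\chi(\sigma+\bar\sigma)\pm\chi(\sigma-\bar\sigma)}.$$
By (3.4) they are $O(e^{-2pr})$ and differ from those of $f'(Q)^\sharp$ by $O(\varepsilon^2)$.

Let $H^k_b=e^{-b\langle y\rangle}H^k$. We use $b\in\{0,\pm\kappa\}$, with $0<\kappa\le p$ fixed below. Let $\|\cdot\|_*$ be the maximum of the three operator norms $H_b^1\to L_b^2$. By (2.4) and (3.4),
$$\|M_d-M_\infty\|_*+\|M_1-M_0\|_*\le Cc_0.\tag{4.1}$$
In the analytic case, $M_d$ and $M_1$ are holomorphic on $\mathcal O(\rho_0)$, and these bounds hold there. Under (H), corresponding bounds hold for every $z$-derivative.

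**Step 2: resolvents.** We claim that there are $\mu,\kappa,c_1>0$ with the following property. If $M$ is within $c_1$ of $M_0$ or $M_\infty$ in $\|\cdot\|_*$, then $R_M(s)=(M-\mu-is)^{-1}$ exists for all real $s$, and
$$\|R_M(s)\|_{H_b^{-k}\to H_b^l}\le C\langle s\rangle^{-1+(k+l)/2},\qquad k,l\in\{0,1\}.\tag{4.2}$$

For $b=0$, this says that $M-\mu-is$ is uniformly invertible from $H^1$, normed by $\|\nabla g\|+\langle s\rangle^{1/2}\|g\|$, to the dual space. For $M_\infty$ and $0<\mu\le\frac12$ it follows by Fourier transform.

The difference $M_0-M_\infty$ is compact between these spaces and has norm $O(\langle s\rangle^{-1})$. So for $M_0$ it suffices to prove injectivity for each $s$.

Split the space into the complexifications of $\mathcal T$ and of its $\omega$-complement. This splitting commutes with $M_0$. On the first summand $M_0$ is nilpotent, and $\mu+is\ne0$. On the second, (2.1) gives, for small $\mu$,
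$$\operatorname{Re}\big(\Sigma(M_0-\mu-is)g,g\big)=\big((\mathcal L^\sharp-\mu\Sigma)g,g\big)\ge c\|g\|_{H^1}^2.\tag{4.3}$$
This proves injectivity.

Conjugation by $e^{b\langle y\rangle}$ changes $M_0$ and $M_\infty$ by $O(\kappa)$ as maps $H^1\to L^2$. A Neumann series now gives the claim.

**Step 3: projections.** For such $M$ define
$$\Pi(M)=\Pi_\infty+\frac1{2\pi}\int_{\mathbb R}\big(R_M(s)-R_{M_\infty}(s)\big)\,ds .$$
By the resolvent identity and (4.2), the integrand is $O(\langle s\rangle^{-3/2})$ on $L^2$, and
$$\|\Pi(M)-\Pi(M')\|_{L^2\to L^2}\le C\|M-M'\|_*.\tag{4.4}$$

This is the spectral projection of $M$ for the half-plane to the right of $\mu+i\mathbb R$. Indeed, it commutes with $M$, and on $H^2$ it equals $\frac1{2\pi}\int(\mu+is)^{-1}R_M(s)M\,ds$. Multiplying two such integrals over nearby lines and using the resolvent identity gives $\Pi(M)^2=\Pi(M)$.

We also have $\Pi(M_d)=\Pi_\infty$. To see this, note that by a Neumann series the resolvent bounds for the upper entry of $M_d$ hold on the whole half-plane to the left of the line. For the lower entry they hold to the right. Closing the contours shows that the integral vanishes.

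Let $\mathcal K$ be the Banach algebra of operators $K$ such that $K$ and $K^*$ map $L^2_{-\kappa}$ boundedly into $H^1_\kappa$. For small $G\in\mathcal K$,
$$\Pi(M_1-G)-\Pi_\infty=\frac1{2\pi}\int R_{M_1-G}\,\big(\Sigma f'(\Phi)^\sharp+G\big)\,R_{M_d}\,ds.$$
The middle factor maps $L^2_{-\kappa}$ to $L^2_\kappa$. By (4.2) the integrand is $O(\langle s\rangle^{-3/2})$ in $\mathcal K$. The same argument applies to differences, so
$$\|\Pi(M_1-G)-\Pi_\infty\|_{\mathcal K}\le C,\qquad\|\Pi(M_1-G)-\Pi(M_1-G')\|_{\mathcal K}\le C\|G-G'\|_{\mathcal K}.\tag{4.5}$$

**Step 4: iteration.** Set
$$G_0=0,\qquad\Pi_j=\Pi(M_1-G_j),\qquad G_{j+1}=i\lambda^{-2}[X\Pi_j,\Pi_j].$$
Every family of projections satisfies $[[X\Pi,\Pi],\Pi]=X\Pi$. Since $[M_1-G_j,\Pi_j]=0$, we get
$$i\lambda^{-2}X\Pi_j-[M_1,\Pi_j]=[G_{j+1}-G_j,\Pi_j].\tag{4.6}$$
On functions of $z$ alone, $X$ has coefficients of size $O(\varepsilon)$.

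In the analytic case, let $\|\cdot\|_j$ be the supremum of the $\mathcal K$-norm over $\mathcal O(\rho_0(1-\frac j{2n}))$. Cauchy's estimate gives
$$\|XK\|_{j+1}\le C\varepsilon n\|K\|_j\le Cc_0\|K\|_j.$$
By (4.5) and induction, for $j\le n$,
$$\|G_{j+1}\|_{j+1}\le Cc_0,\qquad\|G_{j+1}-G_j\|_{j+1}\le Cc_0\|G_j-G_{j-1}\|_j\quad(j\ge1).$$
For small $c_0$ the iteration is thus well defined, and $\|G_{n+1}-G_n\|_{n+1}\le2^{-n}$.

Under (H), differentiating the resolvents shows that (4.5) holds in every $C^k(\mathcal Z;\mathcal K)$. By induction, $G_{j+1}-G_j=O(\varepsilon^{j+1})$ in every $C^k$.

In both cases put $\Pi=\Pi_n=\Pi_\infty+K$. Then $K$ and $\partial_zK$ are bounded in $\mathcal K$.

We now remove the cutoff. The operator $M_2-M_1$ is not small, but it is diagonal, so it commutes with $\Pi_\infty$. It is of first order, with polynomially bounded coefficients supported in $r\ge r_\varepsilon$. Hence it has norm $O(e^{-\kappa r_\varepsilon/2})$ both as a map $H^1_\kappa\to L^2$ and as a map $L^2\to H^{-1}_{-\kappa}$. Its commutator with $K$ is therefore exponentially small, and (4.6) gives
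$$\|iX\Pi-\lambda^2[M_2,\Pi]\|_{L^2\to L^2}\le\eta.\tag{4.7}$$

**Step 5: proof of (a) and (b).** Let $\tilde\Pi=T^\sharp\Pi(T^\sharp)^{-1}$, and define the symmetric operator $S$ by
$$\langle(1+S)w,w\rangle=\operatorname{Re}(\Sigma\tilde\Pi\vec w,\vec w).$$
The term $\Pi_\infty$ contributes $\|w\|^2$, so $S$ comes from $T^\sharp K(T^\sharp)^{-1}$.

The operator $T$ maps $H^1_\kappa$ boundedly into $\mathcal E$. Also,
$$Y_k\tilde\Pi=T^\sharp\big(Y_kK+[Z_k^\sharp,K]\big)(T^\sharp)^{-1}$$
is bounded on $L^2$. This proves (a).

Let $\tilde M=\Sigma(H-f'(\Psi))^\sharp$. By (2.3), $\tilde MT^\sharp-iXT^\sharp=\lambda^2T^\sharp M_2$. Hence
$$iX\tilde\Pi-[\tilde M,\tilde\Pi]=T^\sharp\big(iX\Pi-\lambda^2[M_2,\Pi]\big)(T^\sharp)^{-1}.$$
Since $\Sigma\tilde M$ is Hermitian, the expression in (b) equals $\operatorname{Re}\big(\Sigma(X\tilde\Pi+i[\tilde M,\tilde\Pi])\vec w,\vec w\big)$ for $w\in C_c^\infty$. So (b) follows from (4.7) and density.

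**Step 6: proof of (c).** Let $W\in L^2$ be $\omega$-orthogonal to $\mathcal T$, and put $g_s=R_{M_0}(s)\vec W$. We have $\Pi(M_0)=\frac12+\frac1{2\pi}\,\mathrm{p.v.}\!\int R_{M_0}\,ds$ strongly, and $(\Sigma\vec W,\vec W)=0$. By (4.3),
$$\operatorname{Re}(\Sigma\Pi(M_0)\vec W,\vec W)=\frac1{2\pi}\int\operatorname{Re}(\Sigma g_s,\vec W)\,ds\ge c\int\|g_s\|_{H^1}^2\,ds.$$
The identity $R_{M_\infty}\vec W=g_s+R_{M_\infty}(M_0-M_\infty)g_s$ gives $\|R_{M_\infty}\vec W\|_{H^1}\le C\|g_s\|_{H^1}$. By Plancherel's theorem, $\int\|R_{M_\infty}\vec W\|_{H^1}^2\,ds\ge c\|W\|^2$. The form is therefore at least $c\|W\|^2$.

If $w$ is as in (c), then $T^{-1}w$ is within $O(\varepsilon)\|w\|$ of such a $W$. By (4.1) and (4.4), $\|\Pi-\Pi(M_0)\|\le Cc_0$. Fixing $c_0$ small proves (c). ∎

## 5. Proof of Theorem 1

We take $n=2L+1$ in the smooth case and $c$ small in the analytic case. Then every quantity $\eta$ is at most $\delta^2$.

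By the diamagnetic and Gagliardo–Nirenberg inequalities, and because $Np<2$,
$$\|w\|_{L^{2+b}}^{2+b}\le C\|w\|^b\|w\|_{\mathcal E}^2\qquad(0<b\le2p).\tag{5.1}$$

**Step 1: decomposition.** We write $u=\Psi_\zeta+w$ and impose
$$\omega(w,e_k)=0\quad\text{for all }k.\tag{5.2}$$
The derivative of the left side along $Y_l$ is $-J_{lk}$, where $J_{lk}=\omega(e_l,e_k)-\omega(w,Y_le_k)$. This matrix has a uniformly bounded inverse when $\|w\|$ is small.

Consider a path $u$ that is continuous in $L^2$ and Lipschitz in $\mathcal E^*$. By the implicit function theorem, a solution $\zeta$ of (5.2) continues along it as a Lipschitz path, as long as $\|w\|$ stays small and $z$ stays in $\mathcal Z$.

Apply this first to the segment from $\Psi_{\zeta_0}$ to $u(0)$. The velocity of $\zeta$ has coefficients $O(\delta)$ in the frame $Y_k$. This gives the stated bound on $q(0),v(0)$, and $\|w(0)\|_{\mathcal E}\le C\delta$. In particular $\mathcal N_{\zeta(0)}(w(0))\le C_0\delta^2$.

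Now continue along the solution. Let $C_*$ be a large constant, fixed at the end. We work on an interval $[0,t_1]\subset[0,c\delta^{-\nu}]$ on which
$$\|w\|\le C_*\delta,\qquad z\in\mathcal Z.\tag{5.3}$$
Constants implicit in $\lesssim$ may depend on $C_*$ but not on $c$.

Write $\dot\zeta=X+\sum\beta_kY_k$ and $\mathcal F=f(\Psi+w)-f(\Psi)-f'(\Psi)w$. Then
$$i\partial_tw=(H-f'(\Psi))w-\mathcal F-\mathcal R-i\sum\beta_ke_k,\qquad|\mathcal F|\lesssim|w|^{1+\alpha}+|w|^{1+2p}.\tag{5.4}$$

**Step 2: modulation equations.** Applying $Y_k$ to the definition of $\mathcal R$ gives
$$(H-f'(\Psi))e_k-iXe_k=i[Y_k,X]\Psi-Y_k\mathcal R.$$
The function $[Y_k,X]\Psi$ is a real combination of the $e_l$, so it is $\omega$-orthogonal to $w$. Differentiating (5.2) therefore yields
$$\sum_l\beta_lJ_{lk}=-\langle\mathcal F+\mathcal R,e_k\rangle-\langle w,Y_k\mathcal R\rangle.$$

If $2p\le1$, then $|\mathcal F|\lesssim|\Psi|^{2p-1}|w|^2$. This follows from Taylor's formula where $|w|\le|\Psi|/2$, and from (5.4) elsewhere. By (3.7) it implies $|e_k||\mathcal F|\lesssim|w|^2$. If $2p>1$, then $|\mathcal F|\lesssim|w|^2+|w|^{2p+2}$. In both cases (3.7) and (5.1) give
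$$|\beta|\lesssim\delta^2+\delta^\alpha\|w\|_{\mathcal E}^2.\tag{5.5}$$

**Step 3: energy.** Let $\mathsf E(\zeta)=E(\Psi_\zeta)$. Since $H\Psi-f(\Psi)=iX\Psi-\mathcal R$, we have
$$X\mathsf E=-2\langle\mathcal R,X\Psi\rangle=O(\eta),\qquad Y_k\mathsf E=O(1).$$
Hence $|\frac d{dt}\mathsf E|\lesssim\delta^2+|\beta|$.

By (5.2), $\langle iX\Psi,w\rangle=0$. Expanding the energy gives
$$E(u)=\mathsf E(\zeta)-2\langle\mathcal R,w\rangle+\langle Hw,w\rangle+O\big(\|w\|^2+\|w\|_{L^{2p+2}}^{2p+2}\big).$$
We combine this with $E(u(t))\le E(u(0))$, (5.1) and (5.5), and obtain
$$\|w(t)\|_{\mathcal E}^2\lesssim\delta^2(1+t)+\delta^\alpha(1+t)\sup_{s\le t}\|w(s)\|_{\mathcal E}^2 .$$
The supremum is finite, and $\delta^\alpha(1+t)\le c^\alpha+c$. For small $c$ we absorb the last term. With (5.5) this gives
$$\|w(t)\|_{\mathcal E}^2\lesssim\delta^2(1+t),\qquad|\beta|\lesssim\delta^2,\qquad|\mathsf E(\zeta(t))-\mathsf E(\zeta_0)|\lesssim\delta.\tag{5.6}$$
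Since $|m|\lesssim\varepsilon^3$, the bound on $\beta$ proves (1.4).

By (2.2), (3.5) and the evenness of $Q$,
$$\|\Psi\|^2=\lambda^{2/p-N}\|Q\|^2+O(\varepsilon^2),\qquad\mathsf E=\lambda^{2/p-N}\big(\|Q\|^2h(q,v)+\lambda^2E_*\big)+O(\varepsilon^2),$$
where $E_*$ is the energy of $Q$ without fields. Conservation of mass and (5.6) now give (1.5). In particular, $z$ stays away from the boundary of $\mathcal Z$.

**Step 4: the quasi-particle number.** The function $w$ is bounded in $\mathcal E$ and Lipschitz in $\mathcal E^*$. By Proposition 6(a), $\mathcal N(t)=\mathcal N_{\zeta(t)}(w(t))$ is Lipschitz, and almost everywhere
$$\dot{\mathcal N}=\langle(XS)w,w\rangle+\sum\beta_k\langle(Y_kS)w,w\rangle+2\langle(1+S)w,\partial_tw\rangle.$$
Insert (5.4) and use Proposition 6(b) and (5.6). Young's inequality and the bound $\|Sw\|_{\mathcal E}\lesssim\delta$ then give
$$|\dot{\mathcal N}|\lesssim\delta^3+\int(|w|+|Sw|)\,|\mathcal F|\lesssim\delta^{2+\alpha}+\sum_{b\in\{\alpha,2p\}}\|w\|_{L^{2+b}}^{2+b}.\tag{5.7}$$

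Without (D), we use (5.1) and (5.6) to get
$$|\mathcal N(t)-\mathcal N(0)|\lesssim\delta^{2+\alpha}(1+t)^2.\tag{5.8}$$

Now assume (D). Let $\ell=2p+2$ and $k=2\ell/(Np)>\ell$, so that $(k,\ell)$ is a Strichartz pair. By (5.4), $(i\partial_t-H)w$ is the sum of a term of size $O(\delta)$ in $L^2$ and a term bounded by $C|w|^{\ell-1}$. On an interval $I$ of length at most $\min(1,t_0)$, the Strichartz estimates give
$$\|w\|_{L^k(I;L^\ell)}\lesssim\delta+\|w\|_{L^k(I;L^\ell)}^{\ell-1}.$$
By continuity in the endpoint of $I$, this norm is $O(\delta)$. Hölder's inequality and interpolation with (5.3) give $\int_I\|w\|_{L^{2+b}}^{2+b}\,dt\lesssim\delta^{2+b}$ for $0<b\le2p$. Thus (5.7) yields
$$|\mathcal N(t)-\mathcal N(0)|\lesssim\delta^{2+\alpha}(1+t).\tag{5.9}$$

**Step 5: conclusion.** For $t\le c\delta^{-\nu}$, with $c$ small in terms of $C_*$, (5.8) or (5.9) gives $\mathcal N(t)\le(C_0+1)\delta^2$. By Proposition 6(c), $\|w\|\le C_1\delta$ with $C_1$ independent of $C_*$.

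Choose $C_*=2C_1$. Both conditions in (5.3) are then strictly improved, so they hold on all of $[0,c\delta^{-\nu}]$. Together with (5.6), this proves (1.3). ∎

## 6. Proof of Theorem 3

Here $Q=\sqrt2\operatorname{sech}(\sqrt2x)$. The solution is unique, hence even. By the conservation laws it is bounded in $H^1$, uniformly in $t$ and $\varepsilon$.

The recursion (3.2) is invariant under $(q,v,y)\mapsto(-q,-v,-y)$. So $\Psi_{(0,0,0,1)}$ is even, and it is an admissible datum.

Suppose that $u(t)$ stays within $\varepsilon$ of the bare solitons for $0\le t\le e^{37/\varepsilon}$. Conservation of mass forces $\lambda=1+O(\varepsilon)$. Thus $|u(t,x)|=Q(x-x_0(t))+O(\varepsilon)$ uniformly, for some $x_0(t)$. Since $u$ is even and $Q$ decreases in $|x|$,
$$|u|\le\min\big(Q(x-x_0),Q(x+x_0)\big)+C\varepsilon\le Q(x)+C\varepsilon.\tag{6.1}$$
Taking $x=x_0$ shows that $x_0=o(1)$. Hence $\int_{-1}^1|u|^2\ge c$.

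**A virial weight.** Choose an odd smooth function $G$ with $G(s)=s$ on $[0,2]$ and $G=-4$ on $[3,\infty)$, such that $G\le3$ and $G'\ge-10$ on $[0,\infty)$. Put
$$g(x)=2\int_0^xQ^2+G(\varepsilon x),\qquad\varphi(x)=\int_0^x\exp\Big(2\int_0^{x'}g\Big)dx'.$$
Since $2\int_0^\infty Q^2=2\sqrt2<3$, we have $g\le6$ for $x\ge0$ and $g\le-1$ for $x\ge3/\varepsilon$. Therefore $|\varphi|\le e^{36/\varepsilon}$. Also $\varphi'\ge1$ on $[-1,1]$.

Let $I(t)=\int\varphi\operatorname{Im}(\bar uu_x)\,dx$ and $\ell=\varphi/\varphi'$. The standard virial identity reads
$$\dot I=\int\varphi'\big(|u_x|^2-\tfrac12|u|^4\big)-\tfrac14\varphi'''|u|^2-\varepsilon\varphi V'(\varepsilon x)|u|^2.$$
Using $\varphi''=2g\varphi'$ and integrating by parts, we rewrite it as
$$\dot I=\int\varphi'|u_x+gu|^2+\int\Big(\tfrac12g'-\varepsilon\ell V'(\varepsilon x)-\tfrac12|u|^2\Big)\varphi'|u|^2 .$$
By (6.1), $\frac12|u|^2\le Q^2+C\varepsilon^2$. So the bracket is at least $\varepsilon P-C\varepsilon^2$, where
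$$P(x)=\tfrac12G'(\varepsilon x)-\ell(x)V'(\varepsilon x).$$

**The bound $P\ge\frac12$.** Since $P$ is even, take $x\ge0$ and put $s=\varepsilon x$. From $\ell'=1-2g\ell\ge1-12\ell$ and $\ell(0)=0$ we get $\ell\ge1/13$ for $x\ge1$. Also $-V'(s)=2600\,s/(1+s^2)^2\ge0$.

* For $s\le2$ we have $G'=1$, so $P\ge\frac12$.
* For $2\le s\le3$ we have $-V'\ge78$, so $P\ge-5+6=1$.
* For $s\ge3$ we have $G'=0$ and $\ell'\ge2\ell$. Thus $-\ell V'(\varepsilon x)$ is increasing, and $P\ge6$.

It follows that $\dot I\ge c\varepsilon$ on $[0,e^{37/\varepsilon}]$. But $|I|\le Ce^{36/\varepsilon}$, which is a contradiction for small $\varepsilon$. ∎

## References

[AC] A. H. Ardila, R. Carles, *Soliton dynamics for the cubic–quintic nonlinear Schrödinger equation with a potential*, arXiv:2609.25648.

[AS] W. K. Abou Salem, *Solitary wave dynamics in time-dependent potentials*, arXiv:0707.0272.

[BJ] J. C. Bronski, R. L. Jerrard, *Soliton dynamics in a potential*, Math. Res. Lett. 7 (2000).

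[BM] D. Bambusi, A. Maspero, *Freezing of energy of a soliton in an external potential*, arXiv:1503.08608.

[BP] V. S. Buslaev, G. S. Perelman, *On the stability of solitary waves for nonlinear Schrödinger equations*, Amer. Math. Soc. Transl. (2) 164 (1995).

[C] T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, 2003.

[F] D. Fujiwara, *Remarks on convergence of the Feynman path integrals*, Duke Math. J. 47 (1980).

[FGJS] J. Fröhlich, S. Gustafson, B. L. G. Jonsson, I. M. Sigal, *Solitary wave dynamics in an external potential*, Comm. Math. Phys. 250 (2004).

[GS] Z. Gang, I. M. Sigal, *Relaxation of solitons in nonlinear Schrödinger equations with potential*, Adv. Math. 216 (2007).

[HZ] J. Holmer, M. Zworski, *Soliton interaction with slowly varying potentials*, arXiv:0709.0478.

[JFGS] B. L. G. Jonsson, J. Fröhlich, S. Gustafson, I. M. Sigal, *Long time motion of NLS solitary waves in a confining potential*, arXiv:math-ph/0503009.

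[JP] A. Joye, C.-E. Pfister, *Superadiabatic evolution and adiabatic transition probability between two nondegenerate levels isolated in the spectrum*, J. Math. Phys. 34 (1993).

[Ke] S. Keraani, *Semiclassical limit for nonlinear Schrödinger equation with potential II*, Asymptot. Anal. 47 (2006).

[Kw] M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).

[Mi] L. Michel, *Remarks on non-linear Schrödinger equation with magnetic fields*, arXiv:math/0702882.

[Mu] C. Muñoz, *On the soliton dynamics under slowly varying medium for nonlinear Schrödinger equations*, arXiv:1002.1295.

[Nei] A. I. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

[Nen] G. Nenciu, *Linear adiabatic theory. Exponential estimates*, Comm. Math. Phys. 152 (1993).

[Se] A. Selvitella, *Asymptotic evolution for the semiclassical nonlinear Schrödinger equation in presence of electric and magnetic fields*, J. Differential Equations 245 (2008).

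[Sq] M. Squassina, *Soliton dynamics for the nonlinear Schrödinger equation with magnetic field*, arXiv:0811.2584.

[W] M. I. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985).

[Y] K. Yajima, *Schrödinger evolution equations with magnetic fields*, J. Analyse Math. 56 (1991).
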